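\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\begin{center}
\large{Countable Lebesgue Spectrum for Parabolic Flows and Maps\\ with One Derivative}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We give a criterion for absolutely continuous spectrum in which square summability is required over dyadic time scales only. It yields a commutator theorem with the optimal rate of convergence. As the main application, we prove that a time-change of an ergodic unipotent flow on a finite volume quotient of a semisimple group has countable Lebesgue spectrum as soon as one derivative of its generator lies in $L\log L$. Compactness, unique ergodicity and the Kushnirenko condition are not needed. The same regularity gives Lebesgue spectrum for skew products of nonzero degree and for Furstenberg transformations. For skew products $L\log L$ cannot be replaced by $L^1$: over any irrational rotation, a generic absolutely continuous cocycle of nonzero degree has singular spectrum.
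\end{abstract}

\section{Introduction}

\subsection{Motivation}

Many parabolic systems mix because arcs transverse to the orbits are sheared. This mechanism uses one transverse derivative, as in the work of Marcus on time-changes of horocycle flows \cite{Mar} and of Gabriel, Lema\'nczyk and Liardet on skew products \cite{GLL}. Katok and Thouvenot conjectured that smooth time-changes of horocycle flows have the much stronger property of countable Lebesgue spectrum \cite[Conjecture 6.8]{KT}. On compact surfaces, Forni and Ulcigrai proved that the maximal spectral type is Lebesgue \cite{FU}, Tiedra de Aldecoa independently proved absolute continuity \cite{T1,T2}, and Fayad, Forni and Kanigowski proved that the multiplicity is infinite \cite{FFK}. Simonelli \cite{Sim} turned the method of \cite{FU} into an abstract theorem and applied it to general unipotent flows.

All these spectral results need the shear to be uniform in space, and they need more than one derivative. Uniformity comes either from unique ergodicity or from a smallness condition going back to Kushnirenko \cite{Kus}. Whether that condition can be removed in the noncompact case is left open in \cite{Sim}; see also \cite{T2}. In this paper we remove both requirements.

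\subsection{Statement of results}

Theorem \ref{main} is a general condition for a spectral measure to be absolutely continuous. It includes as a special case the square integrability of correlations on which \cite[Theorem 1]{Sim} rests, but it allows correlations that decay only like a negative power of $\log t$. Theorem \ref{comm} is its commutator form. If the averaged commutator $H(t)/t$ converges strongly to $H$, with an error that is square integrable against $dt/t$, then the spectrum is absolutely continuous on the closure of the range of $H$. No operator norm bounds and no second commutators are involved. Proposition \ref{riesz} shows that this rate is optimal.

Theorem \ref{flows} and Corollary \ref{unip} concern a time-change $U/\alpha$ of an ergodic unipotent flow, where $[X,U]=U$. If $\alpha$ is positive and integrable and $X\alpha\in L\log L$, then the spectrum is countable Lebesgue. This answers the question in \cite{Sim} and extends the Katok--Thouvenot conjecture to all these flows. It covers $C^1$ and Lipschitz time-changes, which to our knowledge is new even on compact surfaces.

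Theorem \ref{maps} and Corollary \ref{anzai} give the corresponding results for skew products and Furstenberg transformations. It is natural to hope that the hypothesis that gives mixing, a derivative in $L^1$, already gives Lebesgue spectrum. Theorem \ref{generic} disproves this for skew products, answering a question recorded in \cite[\S4.1]{KL}. Thus cocycles of nonzero degree in $W^{1,p}$ always have Lebesgue spectrum if and only if $p>1$. We do not decide whether $X\alpha\in L^1$ suffices for time-changes, nor where between $L^1$ and $L\log L$ the exact threshold for skew products lies.

\section{Abstract conditions}

\subsection{Preliminary assumptions}

Let $\{U_t\}$, $t\in\R$ or $t\in\Z$, be a strongly continuous unitary group on a separable Hilbert space $\mathcal H$. In discrete time, integrals in $t$ are sums. We write $\hat\nu(t)=\int e^{it\lambda}d\nu(\lambda)$, and use the same sign for Fourier transforms of functions. Spectral measures are defined by $\hat\mu_{f,g}(t)=\langle U_tf,g\rangle$ and $\mu_f=\mu_{f,f}$. The letter $T$ always denotes a power of $2$, and $\sum_T$ is a sum over powers of $2$.

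Fix a finite complex measure $\nu$, vectors $f,g\in\mathcal H$ and $j\in\{0,1\}$. A \emph{splitting at scale $T$} is an identity
\begin{equation}\label{split}
\Big|\frac{t+t'}{T}\Big|^{j}\,\hat\nu(t+t')=\langle a(t),U_{-t'}g\rangle+\langle U_tf,b(t')\rangle+c(t,t'),
\end{equation}
valid on $[T,4T]^2\cup[-4T,-T]^2$, where $a,b$ are $\mathcal H$-valued and $c$ is scalar. Its \emph{cost} is
\[
\delta_T=\frac1T\Big(\int\|a(t)\|^2dt+\int\|b(t')\|^2dt'+\iint|c(t,t')|^2dt\,dt'\Big).
\]
The trivial splitting $a=b=0$ has cost at most $C\int_{2T\le|t|\le8T}|\hat\nu|^2dt$.

\begin{theorem}\label{main}
Suppose that there is a splitting at every scale $T\ge T_1\ge 1$ and that $\sum_{T\ge T_1}\delta_T<\infty$. Then $\nu$ is absolutely continuous. In continuous time there is moreover an absolute constant $C$ such that, for all $R\ge1$ and $\kappa>0$,
\begin{equation}\label{weak}
\Big|\Big\{\Big|\frac{d\nu}{d\lambda}\Big|>\kappa\Big\}\Big|\le\frac{CR}{\kappa^2}\Big(\int_{|t|\le4T_1}|\hat\nu|^2dt+\sum_{T\ge T_1}\delta_T\Big)+\frac CR\big(\|\nu\|+\|f\|^2+\|g\|^2\big).
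\end{equation}
\end{theorem}

\begin{remark}
The hypotheses of \cite[Theorem 1]{Sim} are used there to obtain $\hat\mu_f=O(|t|^{-\beta})$ with $\beta>1/2$, so that the trivial splittings have summable cost. The gain here comes from $a$ and $b$, whose norms need only be square summable over the scales. In the applications they measure how far $U_tf$ is from being outgoing and $U_{-t'}g$ from being incoming, a decomposition familiar from scattering theory \cite{Enss}. The next lemma is a harmonic analogue of the Kakutani-type criteria for martingales in \cite{KLS}.
\end{remark}

\begin{lemma}\label{poisson}
Let $\sigma\ge|\nu|$ be a finite positive measure on $\R$. Let $N(\lambda,\eta)$ and $w(\lambda,\eta)$, $\eta>0$, be the Poisson integrals of $\nu$ and $\sigma$. If
\[
\mathcal I=\iint\frac{\eta\,|\nabla N|^2}{1+w}\,d\lambda\,d\eta<\infty,
\]
then $\nu$ is absolutely continuous, and $|\{|d\nu/d\lambda|>\kappa\}|\le CR\kappa^{-2}\mathcal I+9\|\sigma\|/R$ for $R\ge1$.
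\end{lemma}

\begin{proof}
We have $|N|\le w\le\|\sigma\|/\eta$ and $\int w\,d\lambda=\|\sigma\|$, and the derivatives of order $k$ of $N$ and $w$ are $O(w/\eta^k)$. Let $Q$ be a smooth function of $(N,w)$ that vanishes with its gradient at the origin. Then $J(\eta)=\int Q\,d\lambda$ satisfies $J''=\int\Delta Q\,d\lambda$, and $|J|+\eta|J'|=O(1/\eta)$ as $\eta\to\infty$. Hence
\begin{equation}\label{green}
\int Q(\lambda,\eta)\,d\lambda=\int_\eta^\infty(y-\eta)\int\Delta Q(\lambda,y)\,d\lambda\,dy.
\end{equation}

First take $Q_R=|N|^2/(w+R)$. Then
\[
\Delta Q_R=\frac{2|Z_R|^2}{w+R},\qquad Z_R=\nabla N-\frac{N\nabla w}{w+R}.
\]
Since $Q_1\le w$, formula \eqref{green} gives $\iint\eta\,\Delta Q_1\le\|\sigma\|$. With $\vartheta=(w+1)/(w+R)$ we have $Z_R=(1-\vartheta)\nabla N+\vartheta Z_1$, and so
\[
0\le\Delta Q_R\le\vartheta\Big(\frac{2|\nabla N|^2}{1+w}+\Delta Q_1\Big).
\]
By \eqref{green} and dominated convergence, $q_R=\sup_\eta\int Q_R\,d\lambda\to0$ as $R\to\infty$. For an open set $O$, the Cauchy--Schwarz inequality gives
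\[
|\nu|(O)\le\liminf_{\eta\to0}\int_O|N|\,d\lambda\le\sqrt{q_R(\|\sigma\|+R|O|)}.
\]
Thus every Lebesgue null set has $|\nu|$-measure at most $\sqrt{q_R\|\sigma\|}$ for all $R$, and $\nu$ is absolutely continuous.

Next put $\beta=|N|^2/(\kappa^2+|N|^2)$, $\varphi=R/(w+R)$ and
\[
Q=\beta\varphi-\frac{2w^2}{R(w+R)}=(\beta-2)\varphi+2-\frac{2w}R.
\]
Since $\Delta\varphi=2|\nabla\varphi|^2/\varphi$ and $\beta\le1$,
\[
\Delta Q\le\varphi\Delta\beta+2|\nabla\beta||\nabla\varphi|-\frac{2|\nabla\varphi|^2}{\varphi}\le\varphi\Big(\Delta\beta+\frac{|\nabla\beta|^2}2\Big)\le\frac{CR}{\kappa^2}\,\frac{|\nabla N|^2}{1+w}.
\]
By \eqref{green}, $\int\beta\varphi\,d\lambda\le CR\kappa^{-2}\mathcal I+2\|\sigma\|/R$ for every $\eta$. Now $\beta\varphi\ge1/4$ where $|N|>\kappa$ and $w\le R$, while $|\{\lambda:w>R\}|\le\|\sigma\|/R$. Let $\eta\to0$ and apply Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
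Suppose first that time is continuous. Use the trivial splitting at all scales $T<T_1$, including $T<1$. These have total cost at most $C\int_{|t|\le4T_1}|\hat\nu|^2$. By Lemma \ref{poisson} with $\sigma=|\nu|+\mu_f+\mu_g$, it is enough to prove that $\mathcal I\le C\sum_T\delta_T$.

Put $z=\eta+i\lambda$. Since $2\pi N=\int e^{-\eta|r|-i\lambda r}\hat\nu(r)\,dr$, the gradient of $N$ is bounded by a constant times the modulus of
\[
\Psi=\int_0^\infty re^{-zr}\hat\nu(r)\,dr
\]
plus that of the analogous integral over $r<0$, which is treated in the same way. By Fubini's theorem and scaling, there is a constant $C_j>0$ such that
\[
\Psi=C_j\int_0^\infty\frac{dS}S\iint_{[S,2S]^2}\Big(\frac{t+t'}S\Big)^je^{-z(t+t')}\hat\nu(t+t')\,dt\,dt'.
\]
For $S\in[T,2T)$ we insert \eqref{split}. The term containing $a$ becomes $(T/S)^j\langle A,B\rangle$, where
\[
A=\int_S^{2S}e^{-zt}a(t)\,dt,\qquad B=\int_S^{2S}e^{-\bar zt'}U_{-t'}g\,dt'.
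\]
Plancherel's theorem gives $\int\|A\|^2d\lambda\le2\pi T\delta_T$. The spectral theorem gives
\[
\|B\|^2\le4e^{-2\eta S}\int\frac{d\mu_g(\xi)}{\eta^2+(\lambda-\xi)^2}\le\frac{4\pi e^{-2\eta T}w}{\eta}.
\]
The term containing $b$ is symmetric. The term containing $c$ has norm at most $Ce^{-\eta T}T\sqrt{\delta_T}$ in $L^2(d\lambda)$, by Plancherel in $t$ and Cauchy--Schwarz in $t'$. Therefore
\[
\Big\|\frac{\eta\,\Psi}{\sqrt{1+w}}\Big\|_{L^2(d\lambda)}\le C\sum_Tk(\eta T)\sqrt{\delta_T},\qquad k(x)=e^{-x}(\sqrt x+x).
\]
Both $\sup_\eta\sum_Tk(\eta T)$ and $\int_0^\infty k(x)\,dx/x$ are finite. Squaring, applying Cauchy--Schwarz and integrating against $d\eta/\eta$ gives $\mathcal I\le C\sum_T\delta_T$.

In discrete time, pass to the suspension $(\tilde U_tv)(r)=U_{\lfloor t+r\rfloor}v(\{t+r\})$ on $L^2([0,1),\mathcal H)$, and regard $f,g$ as constant functions. Let $\tilde\nu$ be the periodic extension of $\nu$ multiplied by $(2\sin(\lambda/2)/\lambda)^2$. Its Fourier transform is the piecewise linear interpolation of $\hat\nu$. Evaluate \eqref{split} at the integers $\lfloor t+r\rfloor$ and $-\lfloor r-t'\rfloor$, and integrate over $r\in[0,1)$. This gives a splitting for $\tilde\nu$ of cost $O(\delta_T+1/T)$; when $j=1$ the change in the weight contributes $O(1/T)$ to $c$. Hence $\tilde\nu$, and with it $\nu$, is absolutely continuous.
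\end{proof}

\subsection{A commutator condition}

Let $D\subset\mathcal H$ be a dense subspace invariant under $\{U_t\}$, and let $X:D\to\mathcal H$ be skew-symmetric. As in \cite{Sim}, put $H(t)=U_{-t}[X,U_t]$ on $D$.

\begin{theorem}\label{comm}
Suppose that $H:D\to\mathcal H$ is linear and that
\begin{equation}\label{rate}
\int_{|t|\ge1}\Big\|\frac{H(t)}tf-Hf\Big\|^2\frac{dt}{|t|}<\infty\qquad\text{for all }f\in D.
\end{equation}
Then every vector in $\overline{Ran(H)}$ has an absolutely continuous spectral measure.
\end{theorem}

\begin{remark}
Strong convergence of the averaged commutator is known to give mixing \cite{T3}. Richard and Tiedra de Aldecoa \cite[\S2]{RT} obtain absolute continuity from a condition like \eqref{rate} with $dt$ in place of $dt/|t|$, together with a domain condition on the limit. This asks for roughly the rate $t^{-1/2}$, whereas $(\log t)^{-1/2-\epsilon}$ suffices in \eqref{rate}.
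\end{remark}

\begin{proof}
Let $f,g\in D$. For fixed $r$ we have $U_rH(t+r)f=H(t)U_rf+[X,U_r]f$, and $H(t)$ is skew-symmetric. By \eqref{rate} there is a sequence $t\to\infty$ along which both $H(t+r)f/t\to Hf$ and $H(t)g/t\to Hg$. Hence $\langle U_rHf,g\rangle=-\langle U_rf,Hg\rangle$.

Write $XU_tf=tU_tHf+\rho_f(t)$, so that $\|\rho_f(t)\|\le\|Xf\|+\|H(t)f-tHf\|$. The identity $\langle XU_tf,U_{-t'}g\rangle+\langle U_tf,XU_{-t'}g\rangle=0$ becomes
\[
(t+t')\,\hat\mu_{Hf,g}(t+t')=-\langle\rho_f(t),U_{-t'}g\rangle-\langle U_tf,\rho_g(-t')\rangle.
\]
After division by $\pm T$ this is a splitting with $j=1$, and the costs are summable by \eqref{rate}. So $\mu_{Hf,g}$ is absolutely continuous for all $g\in D$, and the result follows by density.
\end{proof}

\begin{proposition}\label{riesz}
Let $0<\epsilon_k\le\frac12$, $\frac12\epsilon_k\le\epsilon_{k+1}\le\epsilon_k$ and $\sum\epsilon_k^2=\infty$. There are $\{U_n\}_{n\in\Z}$, $D$ and $X$ as above such that the spectrum is purely singular and, for every $f\in D$,
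\[
\|n^{-1}H(n)f-if\|\le C_f\,\epsilon_k\qquad(4^k\le|n|<4^{k+1},\ k\ge1).
\]
\end{proposition}

\begin{proof}
The Riesz product $\sigma=\prod_{k\ge1}(1+\epsilon_k\cos4^k\lambda)$ is singular because $\sum\epsilon_k^2=\infty$ \cite[Ch.~V, \S7]{Zyg}. Let $U_n$ be multiplication by $e^{in\lambda}$ on $L^2(\sigma)$. Let $D_k$ be the space of trigonometric polynomials of degree at most $4^k$, and $D=\bigcup D_k$.

The partial product $\sigma_k$ has the same Fourier coefficients as $\sigma$ up to order $2\cdot4^k$, and $|\sigma_k'/\sigma_k|\le2\sum_{l\le k}4^l\epsilon_l\le4^{k+1}\epsilon_k$. Hence on $D_k$ the Hermitian form
\[
\langle f',g\rangle+\langle f,g'\rangle=-\int f\bar g\,\sigma_k'\,\frac{d\lambda}{2\pi}
\]
is represented by an operator $B_k$ of norm at most $4^{k+1}\epsilon_k$. Let $\Pi_k$ be the orthogonal projection onto $D_k$, with $\Pi_0=0$, and set
\[
B=\tfrac12\sum_{k\ge1}(\Pi_k+\Pi_{k-1})B_k(\Pi_k-\Pi_{k-1}).
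\]
Then $\langle Bf,g\rangle+\langle f,Bg\rangle=\langle f',g\rangle+\langle f,g'\rangle$ on $D$, and $\|B|_{D_k}\|\le C4^k\epsilon_k$. So $X=d/d\lambda-B$ is skew-symmetric, and $H(n)=in-U_{-n}BU_n+B$. The bound follows because $U_nf\in D_{k+2}$ for large $k$.
\end{proof}

\section{Applications to flows}

\subsection{Time-changes of unipotent flows}

Let $(M,\vol)$ be a nonatomic standard probability space with a measure-preserving Borel action of the affine group. That is, we have two flows $\{h_u\}$ and $\{\phi^X_s\}$ with
\[
\phi^X_s\circ h_u=h_{e^{-s}u}\circ\phi^X_s.
\]
Write $e^{sX}F=F\circ\phi^X_s$. For $\psi\in L^1$ put $\psi_s=\int_0^se^{rX}\psi\,dr$. We say that $X\alpha=\psi$ if, for almost every $x$, we have $\alpha(\phi^X_sx)=\alpha(x)+\psi_s(x)$ for all $s$. As usual, $\psi\in L\log L$ means that $\int|\psi|\log(2+|\psi|)\,d\vol<\infty$.

Let $\alpha>0$ be integrable, normalized so that $\int\alpha\,d\vol=1$. The time-change $\{h^\alpha_t\}$ is defined by
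\[
h^\alpha_{\tau(x,u)}x=h_ux,\qquad\tau(x,u)=\int_0^u\alpha(h_vx)\,dv.
\]
It preserves $\vol_\alpha=\alpha\,\vol$, and we let $U_tf=f\circ h^\alpha_t$ on $\mathcal H=L^2(M,\vol_\alpha)$.

\begin{theorem}\label{flows}
If $\{h_u\}$ is ergodic and $X\alpha\in L\log L$, then $\{h_t^\alpha\}$ has Lebesgue spectrum of infinite multiplicity on $L^2_0(M,\vol_\alpha)$.
\end{theorem}

Let $M=\Gamma\backslash\mathbf G$, where $\Gamma$ is a lattice in a connected semisimple Lie group, and let $U\ne0$ be nilpotent. The Jacobson--Morozov theorem provides $X$ with $[X,U]=U$. The flows $h_ux=x\exp(uU)$ and $\phi^X_sx=x\exp(sX)$ satisfy the relation above, so we obtain the following.

\begin{corollary}\label{unip}
If $U$ generates an ergodic flow on $\Gamma\backslash\mathbf G$, then the flow of $U/\alpha$ has countable Lebesgue spectrum for every positive $\alpha\in L^1$ with $X\alpha\in L\log L$. In particular this holds for every positive Lipschitz $\alpha$ when $M$ is compact, and for every positive $\alpha\in L^1$ of class $C^1$ with $X\alpha$ bounded in general.
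\end{corollary}

\begin{remark}
In \cite[Theorem 2]{Sim} the function $\alpha$ is smooth, and either the flow is uniquely ergodic or $\|X\alpha/\alpha\|_\infty<1$. In the second case the conclusion is absolute continuity alone. For horocycle flows, \cite{T1} treats $C^2$ time-changes in finite volume under Kushnirenko's condition. On compact surfaces, \cite{T2} treats $C^3$ time-changes and \cite{FU} those in a Sobolev space of order greater than $11/2$; see \cite{Rav} for bounds on the spectral densities. Theorem \ref{flows} uses no spectral gap, and it allows $\alpha$ and $1/\alpha$ to be unbounded.
\end{remark}

The proof occupies the rest of this section. The next two subsections will also be used for maps.

\subsection{Sets on which the shear is controlled}

We treat two cases together. In both, $\psi\in L\log L$ is real.
\begin{itemize}
\item[(F)] The setting is that of Theorem \ref{flows}, $\psi=X\alpha$, and $\gamma_s=e^{-s}(\alpha+\psi_s)-\alpha$. Put $\gamma'=\psi-\alpha$ and $d=\int\gamma'\,d\vol=-1$.
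\item[(M)] The maps $h_u$, $u\in\Z$, are the powers of an ergodic automorphism commuting with a measure-preserving flow $\{\phi^X_s\}$. Here $\alpha=1$, $\gamma_s=\psi_s$, $\gamma'=\psi$, and we assume that $d=\int\psi\,d\vol\ne0$. Integrals along $h$ are Birkhoff sums.
\end{itemize}
Let $A_L$ denote the average along $h$ over $[-L,L]$. For $T\ge1$ define
\[
\Theta(x,u,s)=\int_0^u\gamma_s(h_vx)\,dv,\qquad\xi_T(x,u)=T\,\Theta(x,u,1/T),
\]
\[
\varepsilon_T(x)=\int_{|s|\le1}\ \sup_{|u|\le8T}\big|\Theta(x,u,s)-s\,\xi_T(x,u)\big|\,\frac{T\,ds}{(1+T|s|)^4}.
\]
Thus $\Theta$ is the shear of a transverse arc, $\xi_T$ is its slope at scale $1/T$, and $\varepsilon_T$ measures its deviation from linearity. We have $\varepsilon_T\le CA_{8T}\beta_T$, where
\[
\beta_T=T\int_{|\sigma|\le T}|\gamma_{\sigma/T}-\sigma\gamma_{1/T}|\,\frac{d\sigma}{(1+|\sigma|)^4}.
\]
Finally let $\gamma^*=3(\alpha+\sup_{0<|s|\le1}|\psi_s/s|)$, so that $|\gamma_s|\le|s|\gamma^*$ for $|s|\le1$. By Wiener's dominated ergodic theorem, $\gamma^*\in L^1$.

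\begin{lemma}\label{square}
$\sum_T(A_{24T}\beta_T)^2<\infty$ almost everywhere.
\end{lemma}

\begin{proof}
We use a square function of Marcinkiewicz type. Write
\[
T(\psi_{\sigma/T}-\sigma\psi_{1/T})=\int Tk_\sigma(Tr)\,e^{rX}\psi\,dr,
\]
where $k_\sigma$ is the signed indicator of the interval from $0$ to $\sigma$, minus $\sigma\one_{[0,1]}$. Put $L=1+|\sigma|$. The kernel $k_\sigma$ has mean zero, support in $[-L,L]$ and variation at most $2L$. Also $|\hat k_\sigma(\xi)|\le CL^2\min(|\xi|,|\xi|^{-1})$. Hence $\sum_T|\hat k_\sigma(\xi/T)|^2\le CL^4$, and
\[
\sum_T\int_{|r|>2|y|}T\,|k_\sigma(T(r-y))-k_\sigma(Tr)|\,dr\le\sum_{T\le L/|y|}2LT|y|\le CL^2.
\]
These are the $L^2$ bound and the H\"ormander condition of the Hilbert-valued Calder\'on--Zygmund theorem \cite[Ch.~II, \S5]{St}. By that theorem and Calder\'on's transference principle \cite{Cal}, the operator
\[
\mathcal G_\sigma\psi=\Big(\sum_TT^2|\psi_{\sigma/T}-\sigma\psi_{1/T}|^2\Big)^{1/2}
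\]
is of weak type $(1,1)$ and strong type $(2,2)$ on $M$, with constants $CL^2$. Splitting $\psi$ at height $R$ gives
\[
\vol\{\mathcal G_\sigma\psi>CL^2R\}\le\frac1R\int_{|\psi|>R}|\psi|+\frac1{R^2}\int_{|\psi|\le R}|\psi|^2.
\]
Integrating over $R\ge1$ and using $\psi\in L\log L$, we get $\|\mathcal G_\sigma\psi\|_1\le C_\psi L^2$.

In case (F), $\gamma_s=\psi_s-s\alpha+O(s^2\gamma^*)$. The linear term cancels in $\beta_T$, and the error contributes $O(\gamma^*/T)$. So in both cases Minkowski's inequality gives $(\sum_T\beta_T^2)^{1/2}\in L^1$. The Fefferman--Stein inequality \cite{FS}, transferred to $\{h_u\}$, now gives
\[
\vol\Big\{\sum_T(A_{24T}\beta_T)^2>R^2\Big\}\le\frac CR\Big\|\Big(\sum_T\beta_T^2\Big)^{1/2}\Big\|_1.\qedhere
\]
\end{proof}

For a Borel set $E$ put $E_T=\bigcup_{|u|\le8T}h_uE$.

\begin{lemma}\label{good}
There are sets $E$ of measure arbitrarily close to $1$, each with constants $T_0$ and $C_0$, such that for $T\ge T_0$, $x\in E_T$, $|u|\le8T$ and $|s|\le1$,
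\begin{equation}\label{shear}
|\tau(x,u)-u|\le\frac T8,\qquad|\Theta(x,u,s)|\le C_0T|s|,\qquad|\xi_T(x,u)-du|\le\frac{|d|T}4,
\end{equation}
and such that $\sum_T\int_{E_T}\varepsilon_T^2\,d\vol_\alpha<\infty$. We call such sets \emph{good}.
\end{lemma}

\begin{proof}
The functions $T\gamma_{1/T}$ converge to $\gamma'$ almost everywhere and are dominated by $\gamma^*$. So $\sup_{T\ge T'}|T\gamma_{1/T}-\gamma'|\to0$ in $L^1$ as $T'\to\infty$. The ergodic theorem then shows that, for almost every $y$,
\[
\sup_{|u|\le16T}\big(|\tau(y,u)-u|+|\xi_T(y,u)-du|\big)=o(T),\qquad A_{16T}\gamma^*(y)=O(1).
\]
By Egorov's theorem these estimates are uniform on a set $E'$ of measure close to $1$. The cocycle identity then gives \eqref{shear} for any $E\subset E'$.

Next let
\[
E''=\Big\{\sum_T(A_{24T}\beta_T)^2\le R,\ \ \sup_TA_{16T}\alpha\le R\Big\},
\]
and let $E$ be the set of $y\in E'$ with $A_{8T}\one_{E''}(y)\ge\frac12$ for all $T$. By Lemma \ref{square} and the maximal ergodic inequality, $\vol(E'\setminus E)\to0$ as $R\to\infty$. If $x\in E_T$, then $A_{16T}\one_{E''}(x)\ge\frac14$. Also $\varepsilon_T(x)\le CA_{24T}\beta_T(h_vx)$ for all $|v|\le16T$. Therefore
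\[
\one_{E_T}\varepsilon_T^2\le CA_{16T}\big(\one_{E''}(A_{24T}\beta_T)^2\big).
\]
Integrate against $\alpha\,d\vol$, move $A_{16T}$ onto $\alpha$, and sum over $T$. The result is at most $CR^2$.
\end{proof}

\subsection{From shear to splittings}

Fix a real function $p\in C_c^\infty(0,\infty)$. Define Schwartz functions $K^\pm$ by $\hat K^\pm(\xi)=p(\pm\xi)$, and put
\[
K^\pm_T(s)=TK^\pm(Ts),\qquad P^\pm_T=\int K^\pm_T(s)e^{sX}ds.
\]
Define $Q_T$ in the same way from an even function in $C_c^\infty(\R\setminus\{0\})$ that equals $1$ on $\supp p+\supp p$. By the spectral theorem for $e^{sX}$,
\begin{equation}\label{LP}
\sum_T\|Q_TG\|^2_{L^2(\vol)}\le C\|G\|^2_{L^2(\vol)}.
\end{equation}
We call $F$ \emph{Lipschitz along $X$} if $\|e^{sX}F-F\|_\infty\le C|s|$. Bounded functions of this kind are dense in $L^2(\vol)$.

Let $\{U_t\}$ be a unitary group on $\mathcal H=L^2(\vol_\alpha)$, whose norm we denote by $\|\cdot\|$. Let $W_0:L^2(\vol)\to\mathcal H$ be bounded, and suppose that the operators $W_t=U_tW_0$ are uniformly bounded on $L^\infty$. For $T\le\pm t\le4T$ set
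\[
\overline W_t=\int K^\pm_T(s)\,e^{sX}W_te^{-sX}ds.
\]

\begin{proposition}\label{tosplit}
Let $E$ be good. Suppose that for $T\ge T_0$, $T\le|t|\le4T$ and all $|F|\le1$:
\begin{itemize}
\item[(i)] $\|\one_{E_T}(W_t-\overline W_t)F\|^2\le\kappa_T$;
\item[(ii)] if $F$ vanishes off $E$, then $|W_tF|+|\overline W_tF|\le C/T$ off $E_T$.
\end{itemize}
Let $|F|,|G|\le1$, with $F$ Lipschitz along $X$ and $G$ vanishing off $E$. Then for $f=W_0F$, $g=W_0G$ and $\nu=\mu_{f,g}$ there are splittings with $j=0$ and
\[
\delta_T\le C\big(\kappa_T+\|Q_TG\|^2_{L^2(\vol)}+1/T\big).
\]
The constant depends on $F$ and $G$ only through the Lipschitz constant of $F$.
\end{proposition}

\begin{proof}
We take $t,t'\in[T,4T]$ and $P=P^+_T$. Negative times are handled with $P^-_T$. Since $\|e^{sX}\alpha-\alpha\|_{L^1(\vol)}\le C|s|$ and $p$ is real, uniformly bounded functions $v,v'$ satisfy
\begin{equation}\label{almost}
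\|e^{sX}v\|^2\le\|v\|^2+C|s|,\qquad\langle Pv,v'\rangle=\langle v,Pv'\rangle+O(1/T).
\end{equation}
Put
\[
a(t)=\one_{E_T}(I-P)W_tF,\qquad b(t')=PW_{-t'}G.
\]
We have $\hat\nu(t+t')=\langle W_tF,W_{-t'}G\rangle$. By (ii) and \eqref{almost}, the identity \eqref{split} holds with $c=O(1/T)$.

Because $F$ is Lipschitz along $X$, we have $\|PW_tF-\overline W_tF\|_\infty\le C/T$. So $\|a(t)\|^2\le C(\kappa_T+1/T)$ by (i).

To estimate $b$, note that $K_T^-(-r)=K_T^+(r)$, whence
\[
P\overline W_{-t'}=\int e^{sX}W_{-t'}\Big(\int K^+_T(s+r)K^+_T(r)\,e^{rX}dr\Big)ds.
\]
The kernel in the inner integral has Fourier transform supported in $T(\supp p+\supp p)$. Hence $P\overline W_{-t'}=P\overline W_{-t'}Q_T$, and
\[
b(t')=P(W_{-t'}-\overline W_{-t'})G+P\overline W_{-t'}Q_TG.
\]
By (i), (ii) and \eqref{almost}, the first term has squared norm $O(\kappa_T+1/T)$. By \eqref{almost} and the boundedness of $W_0$, the second has squared norm $O(\|Q_TG\|^2_{L^2(\vol)}+1/T)$.
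\end{proof}

\subsection{Absolute continuity}\label{ac}

We return to case (F). Fix a Schwartz function $m$ with $\hat m\in C_c^\infty(0,\infty)$, and choose $p=1$ on the product set $[\frac14,9]\cdot\supp\hat m$. Let $\omega=\min(\alpha,1)$ and
\[
W_0F=\int m(r)\,U_r(\omega F/\alpha)\,dr.
\]
Since $\omega/\alpha\le1$ and $\omega^2/\alpha\le1$, the operators $W_t=U_tW_0$ have the required boundedness properties. Put $\omega_s=e^{-s}e^{sX}\omega$ and
\[
\theta(x,u,s)=\tau(\phi^X_sx,e^{-s}u)=\tau(x,u)+\Theta(x,u,s).
\]
The commutation relation and a change of variables give
\begin{equation}\label{kernel}
e^{sX}W_te^{-sX}F(x)=\int m\big(\theta(x,u,s)-t\big)\,\omega_s(h_ux)\,F(h_ux)\,du.
\end{equation}
Here $\theta$ is increasing in $u$, with $\partial_u\theta\ge\omega_s(h_ux)$. Thus for $|F|\le1$, the part of \eqref{kernel} where $|\theta-t|\ge T/4$ is $O(1/T)$. We also have $|\omega_s-\omega|\le|s|\gamma^*$ for $|s|\le1$.

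Let $E$ be good, and fix $s_0\in(0,1]$ with $C_0s_0\le\frac18$. The values $|s|>s_0$ contribute $O(1/T)$ to $\overline W_tF$, so we may restrict to $|s|\le s_0$. By \eqref{shear},
\begin{equation}\label{theta}
|\theta(x,u,s)-u|\le T/4\qquad(x\in E_T,\ |u|\le8T,\ |s|\le s_0).
\end{equation}
We now verify the conditions of Proposition \ref{tosplit} for $t\in[T,4T]$. Negative times are symmetric.

\medskip\noindent $(ii)$ If $x\notin E_T$ and $y=h_ux\in E$, then $|u|>8T$. By \eqref{theta} and monotonicity, $|\theta(x,u,s)|=|\theta(y,-u,s)|\ge7T$. So \eqref{kernel} is $O(1/T)$.

\medskip\noindent $(i)$ Let $x\in E_T$ and $J=[T/2,8T]$. For $u\notin J$ we have $|\theta-t|\ge T/4$, again by \eqref{theta} and monotonicity. Up to $O(1/T)$ we may therefore integrate over $J$ only.

For $u\in J$ write $\tau=\tau(x,u)$ and $\xi=\xi_T(x,u)$. By \eqref{shear}, $-\xi/T\in[\frac14,9]$. Fourier inversion and the choice of $p$ give
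\[
m(\tau-t)=\int K^+_T(s)\,m(\tau+s\xi-t)\,ds.
\]
The range $|s|>s_0$ contributes $O(T^{-2})$ to this integral. Hence
\[
|(W_t-\overline W_t)F(x)|\le\frac CT+\int_{|s|\le s_0}|K^+_T(s)|\int_J\big|m(\tau+s\xi-t)\,\omega-m(\theta-t)\,\omega_s\big|\,du\,ds,
\]
where $\omega$ and $\omega_s$ are evaluated at $h_ux$. Both $\tau+s\xi$ and $\theta$ lie within $CT|s|$ of $\tau$. So the inner integrand is at most
\[
\frac{C(1+T|s|)^2}{(1+|\tau-t|)^2}\Big(|\Theta(x,u,s)-s\xi|\,\omega(h_ux)+|s|\,\gamma^*(h_ux)\Big).
\]
Since $\int(1+|\tau-t|)^{-2}\omega(h_ux)\,du\le2$, we obtain
\[
|(W_t-\overline W_t)F(x)|\le C\Big(\varepsilon_T(x)+\frac{1+\Lambda_t(x)}T\Big),\qquad\Lambda_t=\int\frac{U_r(\gamma^*/\alpha)}{(1+|r-t|)^2}\,dr.
\]
The left side is also bounded by a constant, so its square is at most $C(\varepsilon_T^2+(1+\Lambda_t)/T)$. As $\int\Lambda_t\,d\vol_\alpha=2\|\gamma^*\|_1$, condition (i) holds with
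\[
\kappa_T=C\int_{E_T}\varepsilon_T^2\,d\vol_\alpha+\frac CT.
\]
This is summable by Lemma \ref{good}.

\medskip
Proposition \ref{tosplit}, the bound \eqref{LP} and Theorem \ref{main} now show that
\[
\mu_{W_0F,W_0G}=|\hat m|^2\,\mu_{\omega F/\alpha,\,\omega G/\alpha}
\]
is absolutely continuous. This holds whenever $F,G$ are bounded, $F$ is Lipschitz along $X$, and $G$ vanishes off some good set. The corresponding vectors $\omega F/\alpha$ and $\omega G/\alpha$ range over dense subsets of $\mathcal H$, and $m$ is arbitrary. So the spectrum is absolutely continuous on $(0,\infty)$. Complex conjugation gives the same on $(-\infty,0)$. By ergodicity, the point $0$ carries only the constants.

\subsection{Maximal spectral type and multiplicity}

As in \cite{FFK}, we use functions supported on thin flow boxes to produce invertible matrices of spectral densities. The estimate \eqref{weak} takes the place of square integrable decay.

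\medskip\noindent\emph{A flow box.} The action of the affine group is essentially free. Indeed, the fixed points of $\{h_u\}$ form a null set by ergodicity. The periodic points form a null set by Poincar\'e recurrence, because $\phi^X_s$ multiplies the least period by $e^{-s}$. At any other point a nontrivial stabilizer meets $\{h_u\}$ trivially and so is abelian. It then lies in a unique conjugate $h_{u(x)}\{\phi^X_s\}h_{-u(x)}$. The relation $u(h_vx)=u(x)+v$ and recurrence show that these points also form a null set.

Discard these null sets. A free measure-preserving action of a Lie group has a cross-section \cite{For}, \cite[Theorem 4.2]{KPV}: there are a Borel set $Y$, meeting almost every orbit, and a relatively compact open neighbourhood $O$ of the identity such that $(o,y)\mapsto oy$ is injective on $O\times Y$. For $x=oy\in OY$ write $y(x)=y$. Each plaque $Oy$ is null, since it has infinitely many disjoint translates under $\{h_u\}$.

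Take a nonzero $\chi\in C_c^\infty(O)$ with $0\le\chi\le1$. Put $F(oy)=\chi(o)$, and $F=0$ off $OY$. The set $\{F>0\}$ has positive measure, because countably many of its translates cover almost all of $M$. Fix a good set $E$ that meets it in positive measure, and fix $m$ as in \S\ref{ac}.

\medskip\noindent\emph{Random signs.} Fix $n\ge1$. Take a refining sequence of finite Borel partitions of $Y$ that separates points. Then $\max_Z\vol(OZ)\to0$, where $Z$ runs over the atoms. For each partition let $\zeta_1,\dots,\zeta_n$ assign independent uniform signs to its atoms, and put
\[
F_i=F\cdot(\zeta_i\circ y),\qquad G_i=\one_EF_i,\qquad f_i=W_0F_i,\qquad g_i=W_0G_i.
\]
The $F_i$ are Lipschitz along $X$, with a constant independent of the partition and the signs. Consequently
\[
\|Q_TG_i\|_{L^2(\vol)}\le\|Q_T\one_E\|_{L^2(\vol)}+C/T.
\]
By Proposition \ref{tosplit}, the measures $\mu_{f_i,g_k}$ have splittings whose costs are bounded by one fixed summable sequence.

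Let $w_t=U_t(\omega F/\alpha)\cdot\omega F\one_E$, so that $0\le w_t\le1$. Then
\[
c_{ik}(t):=\langle U_t(\omega F_i/\alpha),\omega G_k/\alpha\rangle=\sum_{Z,Z'}\zeta_i(Z)\zeta_k(Z')\,z_{ZZ'}(t),
\]
where $z_{ZZ'}(t)$ is the integral of $w_t\,d\vol$ over $\{x\in OZ':h^\alpha_tx\in OZ\}$. The variance of $c_{ik}(t)$ is at most $2\sum z_{ZZ'}^2\le2\max_Z\vol(OZ)$, which tends to $0$. Its mean is $\delta_{ik}\sum_Zz_{ZZ}(t)$, which tends to $\delta_{ik}c_\infty(t)$, where
\[
c_\infty(t)=\int_{\{y(h^\alpha_tx)=y(x)\}}w_t\,d\vol.
\]

If $x\in E$ and $h^\alpha_tx=h_ux$ lie in the same plaque, then $h_u\in OO^{-1}$ by freeness. So $u$ is bounded, and $t=\tau(x,u)$ is bounded by \eqref{shear}. Thus $c_\infty$ has compact support. Also $\int c_\infty\,dt>0$, since a point with $F>0$ stays in its plaque, with $F>0$, for a short time. Hence $\hat c_\infty$ is a nonzero entire function. The measure $\nu_\infty$ with density
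\[
\rho(\lambda)=\frac1{2\pi}|\hat m(\lambda)|^2\,\hat c_\infty(-\lambda)
\]
has a Schwartz Fourier transform, and $\rho\ne0$ almost everywhere on $\{\hat m\ne0\}$.

\medskip\noindent\emph{Conclusion.} Put $\nu_{ik}=\mu_{f_i,g_k}-\delta_{ik}\nu_\infty$. Its Fourier transform is the convolution of $c_{ik}-\delta_{ik}c_\infty$ with a fixed Schwartz function. By bounded convergence, for each $T_1$ the expectation of $\sum_{i,k}\int_{|t|\le4T_1}|\hat\nu_{ik}|^2dt$ tends to $0$ as the partition is refined. Absorbing $\hat\nu_\infty$ into the term $c$ of \eqref{split}, we see that the $\nu_{ik}$ also have splittings with costs bounded by a fixed summable sequence. The quantities $\|\nu_{ik}\|$, $\|f_i\|$ and $\|g_k\|$ are uniformly bounded.

Apply \eqref{weak}, choosing first $R$, then $T_1$, and then the partition and the signs. We obtain a sequence of choices along which the matrix $(d\mu_{f_i,g_k}/d\lambda)$ converges in measure to $\rho$ times the identity. So for almost every $\lambda$ with $\hat m(\lambda)\ne0$, one of these matrices is invertible.

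In the direct integral decomposition of $L^2_0$ over Lebesgue measure, the entries of that matrix are $\langle f_i(\lambda),g_k(\lambda)\rangle$. The fibre over $\lambda$ therefore has dimension at least $n$. Since $n$ and $m$ are arbitrary, the fibres are infinite dimensional for almost every $\lambda>0$, and by conjugation for almost every $\lambda<0$. This completes the proof of Theorem \ref{flows}.\qed

\section{Applications to maps}

\subsection{Skew products and Furstenberg transformations}

Let $S$ be an ergodic automorphism of $(M,\vol)$ that commutes with a measure-preserving flow $\{\phi^X_s\}$. Let $\varphi:M\to\mathbb S^1$ be measurable, and consider the weighted operator $VF=\varphi\cdot(F\circ S)$.

\begin{theorem}\label{maps}
Suppose that $e^{sX}\varphi=e^{i\psi_s}\varphi$ for all $s$, where $\psi\in L\log L$ is real and $\int\psi\,d\vol\ne0$. Then $V$ has purely absolutely continuous spectrum. If $S$ has an eigenvalue that is not a root of unity, then the maximal spectral type of $V$ is Lebesgue.
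\end{theorem}

\begin{proof}
We are in case (M), with $h_n=S^n$. Reversing the flow if necessary, assume that $d>0$. Take $W_n=U_n=V^n$, and $p=1$ on $[d/2,5d]$. Since $e^{sX}V^ne^{-sX}=e^{i\Theta(\cdot,n,s)}V^n$,
\[
\overline W_n=\Big(\int K^\pm_T(s)\,e^{i\Theta(\cdot,n,s)}ds\Big)V^n.
\]
Let $E$ be good and $T\le\pm n\le4T$. If $F$ vanishes off $E$, then $W_nF$ and $\overline W_nF$ vanish off $E_T$. This is condition (ii) of Proposition \ref{tosplit}.

For $x\in E_T$, the bounds \eqref{shear} give $\int K^\pm_T(s)e^{is\xi_T(x,n)}ds=p(\pm\xi_T(x,n)/T)=1$. So $|(W_n-\overline W_n)F|\le C(\varepsilon_T+1/T)$ on $E_T$ when $|F|\le1$. This is condition (i), with summable $\kappa_T$. Theorem \ref{main} and density give absolute continuity.

An eigenfunction of $S$ with eigenvalue $e^{i\vartheta}$ conjugates $V$ to $e^{i\vartheta}V$. If $\vartheta/2\pi$ is irrational, the maximal spectral type is then quasi-invariant under an irrational rotation. Being absolutely continuous, it is Lebesgue.
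\end{proof}

Let $y$ be irrational and $n\ge2$. A Furstenberg transformation $S_n$ of $\T^n$ is given by $x_1\mapsto x_1+y$ and
\[
x_k\mapsto x_k+b_{k,1}x_1+\dots+b_{k,k-1}x_{k-1}+\eta_k(x_1,\dots,x_{k-1})\qquad(2\le k\le n),
\]
where $b_{k,l}\in\Z$, $b_{k,k-1}\ne0$, and $\eta_k:\T^{k-1}\to\R$ is measurable. The case $n=2$ is an Anzai skew product of nonzero degree.

\begin{corollary}\label{anzai}
If each $\eta_k$ is absolutely continuous in $x_{k-1}$, with $\partial_{k-1}\eta_k\in L\log L$, then $S_n$ has countable Lebesgue spectrum on the orthocomplement of the functions of $x_1$.
\end{corollary}

\begin{proof}
That orthocomplement is the direct sum of the spaces of functions $F(x_1,\dots,x_{k-1})e^{2\pi ilx_k}$, with $2\le k\le n$ and $l\ne0$. On each of them the Koopman operator is a weighted operator over $S_{k-1}$. The map $S_{k-1}$ commutes with translations in $x_{k-1}$, and it is ergodic by induction on $k$. Apply Theorem \ref{maps} with $\psi=2\pi l(b_{k,k-1}+\partial_{k-1}\eta_k)$.
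\end{proof}

\begin{remark}
Earlier results ask for more than one derivative: for instance, a derivative of bounded variation in \cite{ILR}, a Dini-continuous derivative in \cite{T2}, and class $C^2$ in \cite{Sim}. See also \cite{Iw}. Corollary \ref{anzai} applies to all $C^1$ cocycles and to all $W^{1,p}$ cocycles with $p>1$.
\end{remark}

\subsection{Cocycles with singular spectrum}

Let $W^{1,1}(\T)$ be the Banach space of real absolutely continuous functions on $\T$. The skew products in the next theorem are all mixing on the orthocomplement of the functions of $x_1$ \cite{GLL}.

\begin{theorem}\label{generic}
Let $y$ be irrational and $d\in\Z\setminus\{0\}$. For $\eta$ in a dense $G_\delta$ subset of $W^{1,1}(\T)$, the map
\[
(x_1,x_2)\mapsto(x_1+y,\ x_2+dx_1+\eta(x_1))
\]
has purely singular spectrum.
\end{theorem}

\begin{proof}
For a measurable real function $\eta$, let $V_\eta F(x)=e^{2\pi i(dx+\eta(x))}F(x+y)$, and let $\sigma_\eta$ be the spectral measure of the function $1$. It suffices to prove that $V_\eta$ is singular for generic $\eta$. We can then apply this to $(ld,l\eta)$ for each $l\ne0$, since $\eta\mapsto l\eta$ is a homeomorphism.

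We recall Helson's purity law \cite{Hel}. The absolutely continuous subspace of $V_\eta$ is invariant under multiplication by $e^{\pm2\pi ix}$, so it has the form $L^2(A)$. The set $A$ is invariant under the rotation. Hence $V_\eta$ is either absolutely continuous or singular.

\medskip\noindent\emph{Step 1.} We show that $V_{\epsilon\{x\}}$ is singular for all but countably many $\epsilon$. That a jump produces singular spectrum is due to Iwanik, Lema\'nczyk and Mauduit \cite{ILM}; we include the short computation that we need.

Put $b=d+\epsilon$. Choose convergents $r/q$ of $y$ such that $\delta=y-r/q$ satisfies $q^2\delta\to c$. The function $\Sigma(x)=\sum_{0\le l<q}\{x+ly\}$ has slope $q$, and jumps by $-1$ at the points $-ky$, $0\le k<q$. Since $|\delta|<q^{-2}$, its right limit at $-ky$ is $-kq\delta$ plus a constant independent of $k$. Integrating between the jumps gives
\[
|\hat\sigma_{\epsilon\{x\}}(q)|=\frac{|\sin\pi b|}{\pi|b|}\,\Big|\frac1q\sum_{0\le k<q}e^{-2\pi ibkq\delta}\Big|\longrightarrow\frac{|\sin\pi b|}{\pi|b|}\,\Big|\int_0^1e^{-2\pi ibcv}dv\Big|.
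\]
The limit is nonzero for all but countably many $b$. For such $b$ the operator is not absolutely continuous, so it is singular. A trigonometric polynomial $\eta$ is a coboundary plus a constant, so $V_{\eta+\epsilon\{x\}}$ is singular as well.

\medskip\noindent\emph{Step 2.} Let $\mathcal O_n$ be the set of measurable $\eta$ for which there is a continuous function $0\le\chi\le1$ on the circle with
\[
\int\chi\,d\lambda<1/n,\qquad\int\chi\,d\sigma_\eta>1-1/n.
\]
Then $\sigma_\eta$ is singular exactly when $\eta\in\bigcap_n\mathcal O_n$. Each Fourier coefficient of $\sigma_\eta$ is continuous under convergence in measure of $\eta$. So $\mathcal O_n$ is open in that topology, and $\mathcal O_n\cap W^{1,1}$ is open in $W^{1,1}$.

Let $\eta$ be a trigonometric polynomial. By Step 1, $\eta+\epsilon\{x\}\in\mathcal O_n$ for arbitrarily small $\epsilon>0$. The function $\{x\}$ is a limit in measure of continuous piecewise linear functions $v:\T\to[0,1]$ of variation at most $2$. For one of them, $\eta+\epsilon v\in\mathcal O_n$, and $\|\epsilon v\|_{W^{1,1}}\le3\epsilon$. Thus $\mathcal O_n\cap W^{1,1}$ is dense in $W^{1,1}$. Baire's theorem and the purity law complete the proof.
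\end{proof}

\end{document}
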